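\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\renewcommand{\Re}{\operatorname{Re}}
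\renewcommand{\Im}{\operatorname{Im}}

\title{The left tail of the periodic KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The one-point distributions of the periodic KPZ fixed point are the counterparts on a ring of the Tracy--Widom distributions. We determine their left tails. At every positive time and for every initial condition, the cubic decay known on the line is replaced by decay with exponent $5/2$, with an explicit coefficient that does not depend on the initial condition. For the narrow wedge and flat initial conditions we find the asymptotics up to a factor $1+o(1)$, including the multiplicative constant. The estimates are uniform in time. As a consequence, we prove that the field obeys the Derrida--Lebowitz large deviation principle at large times, and we obtain the exact prefactor of the moment generating function predicted by Prolhac.
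\end{abstract}

\section{Introduction and main results}

Random growth models of the KPZ class on a ring of size $L$, observed at times of order $L^{3/2}$, are expected to share a limit called the periodic KPZ fixed point. Exact formulas for its one-point distributions were found in \cite{Pro16,BL18}. Their small-time limit, large-time limit and right tail were obtained in \cite{BLS22}, and the field conditioned on a large value was described in \cite{BL24}. The subject of this paper is the left tail. We recall the answer on the line before turning to the ring.

\subsection{The left tail on the line}

For the KPZ fixed point on the line \cite{MQR21} with the narrow wedge initial condition, the height at $(0,1)$ has the GUE Tracy--Widom distribution. Its left tail was conjectured in \cite{TW94}, and the proof was completed by the evaluation of the constant factor in the following result.

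\begin{thm}[\cite{DIK08,BBD08}]
As $\ell\to\infty$,
\begin{equation}\label{eq:TW}
F_{\mathrm{GUE}}(-\ell)=2^{1/24}e^{\zeta'(-1)}\,\ell^{-1/8}e^{-\ell^3/12}(1+o(1)),
\end{equation}
where $\zeta$ is the Riemann zeta function.
\end{thm}

The flat initial condition leads to a scaled GOE distribution, which is also treated in \cite{BBD08}. There the exponent $-\ell^3/12$ becomes $-\ell^3/6$.

\subsection{The periodic field}

Let $\T=\R/\Z$, and let $\UC$ be the set of upper semicontinuous functions $\fh:\T\to[-\infty,\infty)$ that are not identically $-\infty$. We write $\cH(\gamma,\tau;\fh)$, for $(\gamma,\tau)\in\T\times(0,\infty)$, for the periodic KPZ fixed point started from $\fh\in\UC$. It is the limit of the height function of the totally asymmetric simple exclusion process (TASEP) on a ring \cite{BL19,BLL26}, and we use the normalization of these papers. Two initial conditions will be singled out and labeled by $\beta$:
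\[
\fh_1\equiv0\quad\text{(flat)},\qquad \fh_2(0)=0\ \text{ and }\ \fh_2=-\infty\text{ elsewhere}\quad\text{(narrow wedge)}.
\]
Set $F_\beta(x;\gamma,\tau)=\prob(\cH(\gamma,\tau;\fh_\beta)\le x)$.

The right tail of $F_2(\,\cdot\,;0,\tau)$ is the same as on the line \cite[Theorem 1.7]{BLS22}. The left tail should feel the ring, because a low value requires the growth to be slowed down over a wide region. Derrida and Lebowitz \cite{DL98} found the exponent $5/2$ in the large deviation function of TASEP on a ring, where time is sent to infinity first. That calculation does not apply at a finite $\tau$. As far as we know, even the exponent of the left tail of $F_\beta$ has not been established for any $\tau$. See \cite{Pro24} for a survey of the physics literature.

\subsection{Results}

The asymptotics take their simplest form in terms of the positive root $\kappa$ of
\begin{equation}\label{eq:kappa}
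\frac{\tau\kappa^2}{3}+\frac{\beta\kappa}{2\pi}=\ell .
\end{equation}
For fixed $\tau$ we have $\kappa=\sqrt{3\ell/\tau}-\frac{3\beta}{4\pi\tau}+O(\ell^{-1/2})$.

\begin{thm}[Narrow wedge and flat initial conditions]\label{thm:sharp}
Let $\beta\in\{1,2\}$ and $\ell,\tau>0$. There is an absolute constant $C_0$ such that if $\kappa\ge C_0$ and $C_0\kappa^{-1}\log\kappa\le\tau\le\kappa^3$, then for every $\gamma$,
\[
F_\beta(-\ell;\gamma,\tau)=\frac{c_\beta}{\tau^{1/2}\kappa^{1/2+\beta/6}}
\exp\left(-\frac{2\tau\kappa^5}{45\pi}-\frac{\beta\kappa^4}{24\pi^2}-\frac{(2-\beta)\kappa^2}{8}+\frac{\pi\tau\kappa}{9}\right)
\left(1+O\Big(\frac1{\tau\kappa}+\frac{\tau}{\kappa^3}\Big)\right),
\]
where the implied constant is absolute and
\[
c_\beta=\frac{\sqrt3}{2}\,(\pi e)^{\beta/12}\,e^{\beta\zeta'(-1)} .
\]
In particular, as $\ell\to\infty$ the formula holds with relative error $O(\ell^{-1/2})$, uniformly for $\gamma\in\T$ and $\tau$ in a compact subset of $(0,\infty)$.
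\end{thm}

\begin{thm}[General initial conditions]\label{thm:general}
Let $\fh\in\UC$, $\gamma\in\T$ and $\tau>0$.
\begin{enumerate}[(a)]
\item We have
\[
\lim_{\ell\to\infty}\ell^{-5/2}\log\prob\big(\cH(\gamma,\tau;\fh)\le-\ell\big)=-\frac{2\sqrt3}{5\pi}\,\tau^{-3/2}.
\]
The same limit holds for $\max_\gamma\cH(\gamma,\tau;\fh)$.
\item Let $t\in(0,1)$. Conditionally on $\cH(0,\tau;\fh)\le-\ell$, the ratio $\cH(\gamma,t\tau;\fh)/\ell$ tends to $-t$ in probability as $\ell\to\infty$.
\end{enumerate}
\end{thm}

Some comments on these statements follow.
\begin{itemize}
\item For fixed $\tau$, expanding $\kappa$ in Theorem \ref{thm:sharp} gives
\[
\log F_\beta(-\ell;\gamma,\tau)=-\frac{2\sqrt3}{5\pi}\frac{\ell^{5/2}}{\tau^{3/2}}+\frac{9\beta}{8\pi^2}\frac{\ell^2}{\tau^2}+O(\ell^{3/2}).
\]
Thus the initial condition first appears in the second term, whereas on the line it changes the first.

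\item The position $\gamma$ is absent from Theorem \ref{thm:sharp}, even in the constant factor.

\item The field of period $p$ is $\cH_p(\gamma,\tau)=p^{1/2}\cH(\gamma/p,p^{-3/2}\tau;\fh_\beta)$. Theorem \ref{thm:sharp} gives $\prob(\cH_p(\gamma,1)\le-\ell)$ up to a factor $1+o(1)$ when $\ell^{-1/2}\ll p\ll\ell^{1/2}/\log\ell$. Its logarithm is asymptotic to $-\frac{2\sqrt3}{5\pi}p\ell^{5/2}$. This reaches the order $\ell^3$ of \eqref{eq:TW} when $p$ is of order $\ell^{1/2}$, so we expect the upper restriction on $p$ to be optimal up to the logarithm. We do not treat the crossover.
\end{itemize}

\subsection{Large deviations in the large-time regime}

Let $\Li_\alpha$ be the polylogarithm. For $z\in\C\setminus[1,\infty)$, set
\begin{equation}\label{eq:AB}
\begin{gathered}
A_1(z)=-\frac{\Li_{3/2}(z)}{\sqrt{2\pi}},\qquad A_2(z)=-\frac{\Li_{5/2}(z)}{\sqrt{2\pi}},\qquad \chi(z)=\frac{\Li_{1/2}(z)}{\sqrt{2\pi}},\\
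B(z)=\frac12\int_0^z\chi(y)^2\,\frac{\dd y}{y},\qquad G_\beta(z)=\beta B(z)-\frac{2-\beta}{4}\log(1-z).
\end{gathered}
\end{equation}
Define $\Lambda$ and $\Theta_\beta$ parametrically by
\begin{equation}\label{eq:DL}
s=-A_1(z),\qquad \Lambda(s)=A_2(z),\qquad \Theta_\beta(s)=\frac{s\,e^{G_\beta(z)}}{\chi(z)},\qquad z\in(-\infty,1).
\end{equation}
Both functions extend real-analytically to all $s\in\R$ (Lemma \ref{lem:Lambda}). The function $\Lambda$ is the Derrida--Lebowitz function \cite{DL98}, which Derrida and Appert \cite{DA99} conjectured to be universal for KPZ growth on a ring. The function $\Theta_\beta$ is the coefficient of the first term in the expansion over Bethe eigenstates that Prolhac \cite{Pro16} derived non-rigorously.

\begin{thm}\label{thm:LD}
\begin{enumerate}[(a)]
\item Every $s_0\in\R$ has a complex neighborhood on which, for some $c>0$,
\[
\E\, e^{s\cH(\gamma,\tau;\fh_\beta)}=e^{\tau\Lambda(s)}\big(\Theta_\beta(s)+O(e^{-c\tau})\big)\qquad\text{as }\tau\to\infty,
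\]
uniformly in $s$ and $\gamma$.
\item For all $\fh\in\UC$ and $\gamma\in\T$, the variables $\cH(\gamma,\tau;\fh)/\tau$ satisfy the large deviation principle with speed $\tau$ and rate function $I(y)=\sup_{s}(sy-\Lambda(s))$.
\end{enumerate}
\end{thm}

Taking $s_0=0$ gives every cumulant up to an exponentially small error. For example, $\E\,\cH(\gamma,\tau;\fh_2)=-\tau-\frac{\sqrt\pi}{2}+O(e^{-c\tau})$. This sharpens the Gaussian limit of \cite[Theorem 1.5]{BLS22}.

\subsection{Method and structure of the paper}

The function $F_\beta$ is a contour integral over a circle $|z|<1$ of a series indexed by sets of roots of $e^{-v^2/2}=z$. We take our main idea from the study of the right tail by Baik and Liu \cite{BL24}. They choose the radius of the circle according to the deviation, in such a way that one term of the series carries the whole probability and crude determinant bounds dispose of the rest. Their radius is exponentially small.

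For the left tail the same selection works at the exponentially \emph{large} radius $e^{\kappa^2/2}$, far outside the disk in which the formula is stated. Each term is discontinuous across $[1,\infty)$, or is paired with one that is continuous there, and we have to show that all the jumps cancel in the sum. This step gives a rigorous form to Prolhac's observation \cite{Pro20} that the terms are the values of one function on the sheets of a Riemann surface. Continuation of the polylogarithms through the cut was also used in \cite{BLS22}. Theorem \ref{thm:LD} then follows for very negative $s$, and a spectral gap argument extends it to all $s$.

Section \ref{sec:proof} recalls the formula, states four propositions, and deduces the theorems from them. Section \ref{sec:prep} studies the functions \eqref{eq:AB} near $z=1$ and $z=\infty$. The first three propositions are proved in Section \ref{sec:asymp}, and the fourth in Section \ref{sec:gap}. Theorem \ref{thm:sharp} uses only the formulas of \cite{BL18,BL19}. The other two theorems also use the results quoted in Section \ref{sec:setup}.

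\section{Proof of theorems}\label{sec:proof}

\subsection{Set-up}\label{sec:setup}

Theorems \ref{thm:general} and \ref{thm:LD} rely on the following facts.
\begin{enumerate}[(F1)]
\item (\cite{ACS26}) There is a random continuous function $\cL(x,t;y,t')$ of $x,y\in\T$ and $t<t'$, the periodic directed landscape, with these properties. Its increments over disjoint time intervals are independent. For $t<t'<t''$ it satisfies $\cL(x,t;y,t'')=\max_{u}(\cL(x,t;u,t')+\cL(u,t';y,t''))$. It is the scaling limit of periodic exponential last passage percolation, so its law is invariant under shifts of space and time. In our normalization, for every $\fh\in\UC$ we may take
\[
\cH(\gamma,\tau;\fh)=\max_{x\in\T}\big(\fh(x)+\cL(x,0;\gamma,\tau)\big).
\]
\item (\cite[Theorem 1.4]{BLL26}) Consider TASEP on a half-filled ring of $L$ sites. If the initial height function, with space scaled by $L$ and height by $-L^{1/2}$, converges to $\fh$ in $\UC$, then the centered and rescaled height function at time $2\tau L^{3/2}$ converges to $\cH(\cdot,\tau;\fh)$ in finite-dimensional distributions.
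\item (\cite{SS22}) The total variation mixing time of this TASEP is $O(L^{3/2})$.
\item (\cite[Theorem 1.7]{BLS22}) For each $\tau$ there is $c>0$ such that $1-F_2(x;0,\tau)\le e^{-cx^{3/2}}$ for large $x$.
\end{enumerate}

Adding a constant to $\fh$ adds the same constant to $\cH$, so we always assume that $\max\fh=0$. Let $x_\fh$ be a maximizer, and put $M_{t,t'}=\max_{x,y}\cL(x,t;y,t')$. Then
\begin{equation}\label{eq:sandwich}
\cL(x_\fh,0;\gamma,\tau)\le\cH(\gamma,\tau;\fh)\le\max_{\gamma'}\cH(\gamma',\tau;\fh)\le M_{0,\tau}.
\end{equation}
If $0<t_1<t_2<t_3$ and $(x_*,y_*)$ is a measurable choice of maximizer for $M_{t_1,t_2}$, then
\begin{equation}\label{eq:three}
\cL(0,0;0,t_3)\ge\cL(0,0;x_*,t_1)+M_{t_1,t_2}+\cL(y_*,t_2;0,t_3).
\end{equation}
Given $\cL(\cdot,t_1;\cdot,t_2)$, the two outer terms on the right are independent, with distribution functions $F_2(\cdot\,;x_*,t_1)$ and $F_2(\cdot\,;-y_*,t_3-t_2)$.

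\subsection{Formula of the one-point distributions}

Let $\Omega=\C\setminus(\{0\}\cup[1,\infty))$. For $z\in\Omega$ the equation $e^{-v^2/2}=z$ has no solution on the imaginary axis. Set
\[
R_z=\{v: e^{-v^2/2}=z,\ \Re v>0\},\qquad g(v)=\frac{\tau v^3}{3}-xv,
\]
and, using the principal logarithm,
\begin{equation}\label{eq:W}
W(v)=W(v,z)=\exp\left(\frac1{2\pi}\int_\R\frac{\log(1-ze^{-q^2/2})}{v+\ii q}\,\dd q\right),\qquad \Re v>0 .
\end{equation}
For finite sets $S,\hat S$ of equal size, let
\begin{equation}\label{eq:Cauchy}
\sK(S;\hat S)=\det\Big(\frac1{v+\hat v}\Big)_{v\in S,\,\hat v\in\hat S}=\frac{\Delta(S)\Delta(\hat S)}{\prod_{v\in S,\,\hat v\in\hat S}(v+\hat v)},
\end{equation}
where $\Delta$ is the Vandermonde product. By \cite{BL18,BL19},
\begin{equation}\label{eq:F}
F_\beta(x;\gamma,\tau)=\oint\sC(z)\sD(z)\frac{\dd z}{2\pi\ii z},\qquad \sC(z)=e^{xA_1(z)+\tau A_2(z)+G_\beta(z)},
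\end{equation}
where the contour is a circle about $0$ of radius less than $1$, and
\begin{align}
\sD(z)&=\sum_{S}(-1)^{|S|}\,\sK(S;S)\prod_{v\in S}\frac{W(v)^2e^{2g(v)}}{v}&&\text{if }\beta=1,\label{eq:D1}\\
\sD(z)&=\sum_{|S|=|\hat S|}(-1)^{|S|}\,\sK(S;\hat S)^2\prod_{v\in S}\frac{W(v)^2e^{g(v)+\gamma v^2/2}}{v}\prod_{v\in\hat S}\frac{W(v)^2e^{g(v)-\gamma v^2/2}}{v}&&\text{if }\beta=2.\label{eq:D2}
\end{align}
The sums run over finite subsets of $R_z$, and the empty term is $1$.

These are the series expansions of the Fredholm determinants in \cite[Section 4]{BL18}; for $\beta=2$ see also the case $m=1$ of \cite[Section 2.2]{BL24}. Those papers use the roots $-v$, and in place of \eqref{eq:W} they write
\begin{equation}\label{eq:Wold}
\log W(v,z)=-\int_v^{+\infty}\chi\big(ze^{(v^2-y^2)/2}\big)\,\dd y,\qquad |z|<1.
\end{equation}
The two expressions agree, because each has the expansion $-\sum_{k\ge1}\frac{z^k}{k\sqrt{2\pi k}}\int_0^\infty e^{-vt-t^2/(2k)}\dd t$.

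\subsection{The integrand outside the unit disk}

\begin{lemma}\label{lem:gram}
The functions $\sC$ and $\sD$ are analytic in $\Omega$, and
\[
|\sD(z)-1|\le\prod_{v\in R_z}(1+\epsilon_v)^2-1,\qquad\text{where}\quad \epsilon_v=\frac{|W(v)|^2\max\{|e^{g(v)}|,|e^{2g(v)}|\}}{2|v|\Re v}.
\]
\end{lemma}

\begin{proof}
We have $\frac1{v+\hat v}=\int_0^\infty e^{-vt}e^{-\hat vt}\dd t$. A determinant of inner products is bounded by the product of the norms of the vectors, so
\[
|\sK(S;\hat S)|\le\prod_{v\in S}(2\Re v)^{-1/2}\prod_{v\in\hat S}(2\Re v)^{-1/2}.
\]
Since $\Re(v^2)$ is constant on $R_z$, the factors containing $\gamma$ in \eqref{eq:D2} have a product of modulus one. Summing over all subsets gives the bound. Locally in $\Omega$, the roots $\sqrt{-2\log z+4\pi\ii k}$ are analytic, their real parts are bounded below, $W$ is bounded on them, and $\Re g\le C-c|k|^{3/2}$ on them. Hence the series converge locally uniformly.
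\end{proof}

\subsection{Four propositions}

The first proposition removes the restriction on the radius in \eqref{eq:F}.

\begin{prop}\label{prop:entire}
The product $\sC(z)\sD(z)$ extends to an analytic function $\Phi(z)$ on $\C\setminus\{0\}$.
\end{prop}

\begin{defn}
Let $\kappa$ be given by \eqref{eq:kappa}. We call $(\ell,\tau)$ \emph{admissible} if $\kappa\ge C_0$ and $\tau\kappa\ge C_0\log\kappa$, where $C_0$ is a large absolute constant. For $|\Im\mu|<\pi$, define
\[
f(\mu)=-\ell A_1(-e^\mu)+\tau A_2(-e^\mu)+G_\beta(-e^\mu),
\]
so that $\sC(-e^\mu)=e^{f(\mu)}$ when $x=-\ell$. Also set
\[
\cR=\Big\{\mu:\Big|\Re\mu-\frac{\kappa^2}2\Big|\le3,\ |\Im\mu|<\pi\Big\},\qquad \sigma^2=\frac{2\tau\kappa}{3\pi}+\frac{\beta}{2\pi^2}.
\]
\end{defn}

The second proposition locates the critical point of $f$, and the third says that only the empty term of $\sD$ contributes. In both, the implied constants are absolute and do not depend on $C_0$.

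\begin{prop}\label{prop:saddle}
For admissible $(\ell,\tau)$ we have $f''=\sigma^2(1+O(\kappa^{-2}))$ on $\cR$. There is a unique real $\nu_*\in\cR$ with $f'(\nu_*)=0$. It satisfies $|\nu_*-\kappa^2/2|\le1$ and
\[
f(\nu_*)=-\frac{2\tau\kappa^5}{45\pi}-\frac{\beta\kappa^4}{24\pi^2}-\frac{(2-\beta)\kappa^2}{8}+\frac{\pi\tau\kappa}{9}-\frac\beta6\log\kappa+\frac{\beta}{12}\log(\pi e)+\beta\zeta'(-1)+O\Big(\frac1{\tau\kappa}+\frac\tau{\kappa^3}\Big).
\]
\end{prop}

\begin{prop}\label{prop:oneterm}
For admissible $(\ell,\tau)$ and every $\gamma$,
\[
F_\beta(-\ell;\gamma,\tau)=\frac{e^{f(\nu_*)}}{\sqrt{2\pi f''(\nu_*)}}\Big(1+O\big(\sigma^{-1}\kappa^{-2}\big)\Big).
\]
\end{prop}

The fourth proposition gives the form of the large-time asymptotics without identifying the functions in it. Its proof uses Theorem \ref{thm:sharp}, which does not depend on it.

\begin{prop}\label{prop:gap}
There are $T>0$ and a real-analytic function $\tilde\Lambda:\R\to\R$ with the following property. Let $\fh\in\UC$, and write $\tau=1+nT+r$ with $n$ a positive integer and $r\in[1,T+1)$. Then
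\[
\E\,e^{s\cH(\gamma,\tau;\fh)}=e^{\tau\tilde\Lambda(s)}\big(\tilde\Theta(s;r,\gamma,\fh)+O(e^{-c\tau})\big)
\]
uniformly in $r$, $\gamma$, and $s$ in a complex neighborhood of any given $s_0\in\R$. The function $\tilde\Theta$ is analytic in $s$ there. For each real $s$ it is bounded above and below by positive constants independent of $r$ and $\gamma$.
\end{prop}

\subsection{Proof of Theorems \ref{thm:sharp}, \ref{thm:general} and \ref{thm:LD}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Insert Proposition \ref{prop:saddle} in Proposition \ref{prop:oneterm}. We have
\[
2\pi f''(\nu_*)=\frac{4\tau\kappa}3\Big(1+O\Big(\frac1{\tau\kappa}+\frac1{\kappa^2}\Big)\Big).
\]
Since $2\kappa^{-2}\le(\tau\kappa)^{-1}+\tau\kappa^{-3}$, all the errors are of the stated size.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $I_\tau=\frac{2\sqrt3}{5\pi}\tau^{-3/2}$. By Theorem \ref{thm:sharp}, $\ell^{-5/2}\log F_2(-\ell;\gamma,\tau)\to-I_\tau$ uniformly in $\gamma$.

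(a) The upper bound follows from the first inequality in \eqref{eq:sandwich}. For the lower bound it suffices to consider $M_{0,\tau}$. For $\delta,\varepsilon>0$, the inequality \eqref{eq:three} gives
\[
\prob(M_{0,\tau}\le-\ell)\ge F_2\big(-(1+2\delta)\ell;0,\tau+2\varepsilon\big)-2\sup_\gamma F_2(-\delta\ell;\gamma,\varepsilon).
\]
If $\varepsilon$ is small in terms of $\delta$, then $\delta^{5/2}I_\varepsilon>(1+2\delta)^{5/2}I_{\tau+2\varepsilon}$, and the last term is negligible. Thus
\[
\liminf_{\ell\to\infty}\ell^{-5/2}\log\prob(M_{0,\tau}\le-\ell)\ge-(1+2\delta)^{5/2}I_\tau .
\]
Now let $\delta\to0$.

(b) The variables $X=\cH(\gamma,t\tau;\fh)$ and $Y=\cL(\gamma,t\tau;0,\tau)$ are independent, and $X+Y\le\cH(0,\tau;\fh)$. Fix $0<\delta<\min\{t,1-t\}$. Split the range of $-X/\ell$ into $(-\infty,0]$, $[1,\infty)$, and finitely many short subintervals of $[0,1]$. Apply (a) to $X$ and $Y$ on each piece and let the mesh tend to zero. This gives
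\[
\limsup_{\ell\to\infty}\ell^{-5/2}\log\prob\big(X+Y\le-\ell,\ |X+t\ell|\ge\delta\ell\big)\le-I_\tau\min_{a\in[0,1],\,|a-t|\ge\delta}\left(\frac{a^{5/2}}{t^{3/2}}+\frac{(1-a)^{5/2}}{(1-t)^{3/2}}\right).
\]
The function of $a$ is strictly convex and takes its minimum value $1$ at $a=t$. So the right side is less than $-I_\tau$, and the claim follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LD}]
Let $y_0$ be large, let $y$ lie in a compact subset of $(-\infty,-y_0]$, and take $\ell=-\tau y$. As $\tau\to\infty$ we have $\kappa\to\sqrt{3|y|}$, so $(\ell,\tau)$ becomes admissible. For real $\nu$, put $s=-A_1(-e^\nu)$. Then
\[
f(\nu)=\tau p_y(\nu)+G_\beta(-e^\nu),\qquad p_y(\nu)=\Lambda(s)-ys .
\]
By Proposition \ref{prop:saddle}, $p_y''=\lim f''/\tau$ is bounded below by a positive constant for $|\nu-\frac32|y||\le2$, and $p_y'(\nu_*)=O(1/\tau)$. Hence $p_y$ has a unique critical point $\nu_y$ in this interval, and $\nu_*=\nu_y+O(1/\tau)$.

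The corresponding value $s_y$ satisfies $\Lambda'(s_y)=y$. Since $\dd s/\dd\nu=\chi$, we also have $p_y''(\nu_y)=\Lambda''(s_y)\chi(-e^{\nu_y})^2$. Thus $\Lambda''(s_y)>0$, and $s_y$ is a smooth increasing function of $y$ that tends to $-\infty$ with $y$. Put $J(y)=ys_y-\Lambda(s_y)$, so that $J'=s_y$ and $J''=1/\Lambda''(s_y)$. Proposition \ref{prop:oneterm} gives, uniformly in $y$,
\begin{equation}\label{eq:BR}
F_\beta(\tau y;\gamma,\tau)=\frac{\Theta_\beta(s_y)\,e^{-\tau J(y)}}{|s_y|\sqrt{2\pi\tau\Lambda''(s_y)}}\,(1+o(1)).
\end{equation}

By \eqref{eq:A12}, $\Lambda(s)/|s|\to\infty$ as $s\to-\infty$. Fix $s$ so negative that $s<s_{-y_0}$ and $\Lambda(s)>|s|y_0$. Write $\cH=\cH(\gamma,\tau;\fh_\beta)$ and
\[
\E\,e^{s\cH}=|s|\tau\int_\R e^{s\tau y}F_\beta(\tau y;\gamma,\tau)\,\dd y .
\]
The range $y>-y_0$ contributes at most $e^{|s|y_0\tau}$. By Markov's inequality and Proposition \ref{prop:gap}, the range $y<-y_1$ contributes at most $|s|e^{-\tau y_1}\E\,e^{(s-1)\cH}\le e^{(C(s)-y_1)\tau}$. Both are $o(e^{\tau\Lambda(s)})$ if $y_1$ is large. On $[-y_1,-y_0]$ we use \eqref{eq:BR} and Laplace's method at $y=\Lambda'(s)$. The result is
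\[
\E\,e^{s\cH}=\Theta_\beta(s)e^{\tau\Lambda(s)}(1+o(1)).
\]

Compare this with Proposition \ref{prop:gap}, letting $n\to\infty$ with $r$ and $\gamma$ fixed. We find that $\tilde\Lambda=\Lambda$ and $\tilde\Theta(\cdot\,;r,\gamma,\fh_\beta)=\Theta_\beta$ on a half-line. All four functions are real-analytic on $\R$, so both identities hold everywhere. This proves (a). It also shows that $\tau^{-1}\log\E\,e^{s\cH(\gamma,\tau;\fh)}\to\Lambda(s)$ for all $\fh$ and all real $s$. Since $\Lambda$ is differentiable, (b) follows from the G\"artner--Ellis theorem.
\end{proof}

\section{Preparations}\label{sec:prep}

\subsection{Behavior near the cut}

Write $z=e^\eta$ and $\eta=-w^2/2$. As $w$ ranges over the star-shaped domain $\cW=\{w:|\Im(w^2)|<2\pi\}$, the variable $\eta$ ranges over the strip $\Sigma=\{\eta:|\Im\eta|<\pi\}$. The part $\cW_+=\cW\cap\{\Re w>0\}$ corresponds bijectively to $\Sigma\setminus[0,\infty)$.

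We call a function on $\cW_+$ \emph{regular} if it extends to an even analytic function on $\cW$. Equivalently, it extends to an analytic function of $\eta\in\Sigma$. As a function of $z$, a regular function is therefore analytic across $[1,\infty)$.

\begin{lemma}\label{lem:cut}
The following statements hold on $\cW_+$.
\begin{enumerate}[(a)]
\item The functions $\chi-\frac1w$, $A_1-w$ and $A_2+\frac{w^3}3$ are regular.
\item $W(v,z)=(v+w)\widetilde W(v,\eta)$, where $\widetilde W$ is analytic in $\{\Re v>0\}\times\Sigma$. It is bounded when $\Re v$ is bounded away from $0$ and $\eta$ lies in a compact set.
\item The function $\omega(w)=W(w,z)/(2w)$ extends analytically to $\cW$, and $\omega(w)\omega(-w)=\frac12$.
\item The function $w\,\omega(w)^\beta e^{G_\beta(z)}$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to verify identities for real $w>0$. Put $\xi=q^2/2-\eta=(q^2+w^2)/2$.

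(a) Expanding in $z$ shows that $\chi=\frac1{2\pi}\int_\R\frac{\dd q}{e^\xi-1}$, while $\frac1w=\frac1{2\pi}\int_\R\frac{\dd q}{\xi}$. The difference of the integrands is analytic for $|\Im\xi|<2\pi$ and is $O(q^{-2})$. Thus $\tilde\chi:=\chi-1/w$ is regular. The other two claims follow by integrating
\[
\frac{\dd A_1}{\dd w}=w\chi=1+w\tilde\chi,\qquad \frac{\dd A_2}{\dd w}=-wA_1 .
\]

(b) We have $\frac1{2\pi}\int_\R\log\frac{q^2+w^2}{q^2+1}\,\frac{\dd q}{v+\ii q}=\log\frac{v+w}{v+1}$. Hence the factorization holds with
\begin{equation}\label{eq:Wtilde}
\widetilde W(v,\eta)=\frac1{v+1}\exp\left(\frac1{2\pi}\int_\R\log\Big[(q^2+1)\frac{1-e^{-\xi}}{2\xi}\Big]\frac{\dd q}{v+\ii q}\right).
\end{equation}
The function $(1-e^{-\xi})/\xi$ has no zeros for $|\Im\xi|<2\pi$. So the logarithm is analytic in $\eta\in\Sigma$, and it is $O(q^{-2})$ locally uniformly in $\eta$.

(c) By \eqref{eq:Wold}, $\log W(w,z)=-\int_w^\infty\chi(e^{-y^2/2})\dd y$. Therefore $(\log\omega)'=\tilde\chi$, which is even. It follows that $\omega$ extends to $\cW$ and that $\omega(w)\omega(-w)=\omega(0)^2$. Now $\omega(w)=\widetilde W(w,\eta)$. The logarithm in \eqref{eq:Wtilde} is even in $q$, so we may replace the kernel $\frac1{2\pi(w+\ii q)}$ by $\frac{w}{2\pi(w^2+q^2)}$. This kernel has mass $\frac12$ and concentrates at $q=0$ as $w\downarrow0$. The bracket equals $\frac12$ at $q=w=0$. Thus $\omega(0)=2^{-1/2}$.

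(d) Since $\dd B/\dd w=-w\chi^2/2$,
\[
\frac{\dd}{\dd w}\log\big(w\omega^2e^{2B}\big)=\frac1w+2\tilde\chi-w\Big(\frac1w+\tilde\chi\Big)^2=-w\tilde\chi^2 .
\]
This is odd, so $\log(w\omega^2e^{2B})$ is regular, which settles $\beta=2$. For $\beta=1$, write
\[
\log\big(w\omega e^{G_1}\big)=\frac12\log\big(w\omega^2e^{2B}\big)-\frac14\log\frac{e^\eta-1}{2\eta}.
\]
The last logarithm is analytic in $\Sigma$.
\end{proof}

\begin{lemma}\label{lem:Lambda}
The functions $\Lambda$ and $\Theta_\beta$ in \eqref{eq:DL} extend to real-analytic functions on $\R$. For $s>-A_1(1)$ they are given, with $u>0$ and $z=e^{-u^2/2}$, by
\[
s=2u-A_1(z),\qquad\Lambda=\frac{2u^3}3+A_2(z),\qquad\Theta_\beta=\frac{s\,e^{G_\beta(z)}}{2/u-\chi(z)}\left(\frac{W(u,z)^2}{2u^2}\right)^\beta .
\]
\end{lemma}

\begin{proof}
For $z<1$ we have $\frac{\dd s}{\dd z}=\frac{\chi}{z}=\frac1{2\pi}\int_\R\frac{\dd q}{e^{q^2/2}-z}>0$, and $s\to-\infty$ as $z\to-\infty$ by \eqref{eq:A12}. So $\Lambda$ and $\Theta_\beta$ are analytic for $s<-A_1(1)$.

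By Lemma \ref{lem:cut}, the functions $s$, $\Lambda$, $w\chi$ and $we^{G_\beta}$ continue analytically from $w>0$ to all real $w$, and at $w=-u$ we obtain the stated formulas. It remains to check that $-\dd s/\dd w=w\chi$ stays positive. It equals $1$ at $w=0$. At $w=-u$ it equals $2-u\chi(e^{-u^2/2})$, which is at least $1$ because $e^\xi-1\ge\xi$. Thus $s$ increases to $+\infty$ as $w\to-\infty$, with nonvanishing derivative.
\end{proof}

\subsection{Behavior at infinity}

Put $\phi_\alpha(\mu)=-\Li_\alpha(-e^\mu)$, so that $\phi_\alpha'=\phi_{\alpha-1}$. We need the classical Sommerfeld expansion uniformly up to the edges of the strip $|\Im\mu|<\pi$.

\begin{lemma}\label{lem:Somm}
Let $\mu=\nu+\ii\theta$. As $\nu\to\infty$, uniformly for $|\theta|<\pi$ and locally uniformly for $\Re\alpha>-1$,
\[
\phi_\alpha(\mu)=\frac{\mu^\alpha}{\Gamma(\alpha+1)}\left(1+\frac{\pi^2\alpha(\alpha-1)}{6\mu^2}+O(\nu^{-4})\right).
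\]
\end{lemma}

\begin{proof}
Let $\varrho(t)=\frac14\cosh^{-2}(t/2)$. This is an even probability density with variance $\pi^2/3$. We have
\begin{equation}\label{eq:conv}
\phi_\alpha(\mu)=\frac1{\Gamma(\alpha+1)}\int_0^\infty t^\alpha\varrho(t-\mu)\,\dd t,
\end{equation}
by series expansion for $\nu<0$ and by analyticity for all $\nu$. Since $|\theta|<\pi$, we can move the path to $[0,\ii\theta]\cup(\ii\theta+[0,\infty))$ without meeting a pole. The part of this path on which $|t-\mu|>\nu/2$ contributes $O(e^{-\nu/3})$. On the rest, $t-\mu$ is real, and we expand $t^\alpha$ about $\mu$ to third order.
\end{proof}

With $K=\sqrt{2\mu}$, $z=-e^\mu$, and primes denoting $\dd/\dd\mu$, the lemma gives
\begin{equation}\label{eq:A12}
\begin{gathered}
A_2=\frac{K^5}{15\pi}+\frac{\pi K}6+O(K^{-3}),\qquad A_2'=A_1=\frac{K^3}{3\pi}+\frac{\pi}{6K}+O(K^{-5}),\\
A_1'=\frac K\pi\big(1+O(K^{-4})\big),\qquad A_1''=\frac1{\pi K}\big(1+O(K^{-4})\big).
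\end{gathered}
\end{equation}
Note also that $B'=\frac12(A_1')^2$.

\subsection{The constant term}

\begin{lemma}\label{lem:B}
As $K=\sqrt{2\nu}\to+\infty$,
\[
B(-e^\nu)=\frac{K^4}{8\pi^2}-\frac16\log K+\frac1{12}\log\pi+\frac16+\zeta'(-1)+O(K^{-4}).
\]
\end{lemma}

\begin{proof}
We have $B(-e^\nu)=\frac1{4\pi}\int_{-\infty}^\nu\phi_{1/2}(\mu)^2\dd\mu$, and we evaluate this by varying the order. Let $-1<\Re\alpha<1$ with $\alpha\ne\pm\frac12$, and set
\[
P_\alpha(\nu)=\frac1{\Gamma(\alpha+1)^2}\left(\frac{\nu^{2\alpha+1}}{2\alpha+1}+\frac{\pi^2\alpha(\alpha-1)}{3}\,\frac{\nu^{2\alpha-1}}{2\alpha-1}\right).
\]
Lemma \ref{lem:Somm} gives $\phi_\alpha^2-P_\alpha'=O(\nu^{2\Re\alpha-4})$, locally uniformly in the whole strip $-1<\Re\alpha<1$. Hence
\begin{equation}\label{eq:Ralpha}
\int_{-\infty}^\nu\phi_\alpha^2=P_\alpha(\nu)+N(\alpha)+O(\nu^{2\Re\alpha-3}),\qquad N(\alpha)=\int_{-\infty}^1\phi_\alpha^2+\int_1^\infty(\phi_\alpha^2-P_\alpha')-P_\alpha(1),
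\end{equation}
and $N$ is meromorphic in the strip.

For $-1<\alpha<-\frac12$ we have $N(\alpha)=\int_\R\phi_\alpha^2$. By \eqref{eq:conv}, $\int_\R\phi_\alpha(\mu)e^{-p\mu}\dd\mu=\pi p^{-\alpha}/\sin\pi p$ for $0<\Re p<1$. Apply Plancherel's identity and let $\Re p\downarrow0$. With $\varepsilon=1-2\alpha$ and $\sinh^{-2}\pi t=4\sum_{k\ge1}ke^{-2\pi kt}$, we find
\[
N(\alpha)=\pi\int_0^\infty\frac{t^{-2\alpha}}{\sinh^2\pi t}\,\dd t=\frac{4\pi\,\Gamma(\varepsilon)\zeta(\varepsilon-1)}{(2\pi)^{\varepsilon}} .
\]
The last expression equals $N(\alpha)$ throughout the strip, by analytic continuation.

Let $\gamma_E$ be Euler's constant. We use $\zeta(-1)=-\frac1{12}$ and $\frac{\Gamma'}{\Gamma}(\frac32)=2-\gamma_E-2\log2$. As $\varepsilon\to0$ with $\nu$ fixed,
\begin{align*}
N(\alpha)&=-\frac\pi{3\varepsilon}+4\pi\zeta'(-1)+\frac\pi3(\gamma_E+\log2\pi)+o(1),\\
P_\alpha(\nu)&=\frac\pi{3\varepsilon}+\frac{2\nu^2}\pi+\frac\pi3(2-\gamma_E-2\log2-\log\nu)+o(1).
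\end{align*}
Letting $\alpha\to\frac12$ in \eqref{eq:Ralpha} therefore gives
\[
\int_{-\infty}^\nu\phi_{1/2}^2=\frac{2\nu^2}{\pi}+4\pi\zeta'(-1)+\frac\pi3\Big(2+\log\frac\pi{2\nu}\Big)+O(\nu^{-2}).
\]
Division by $4\pi$ completes the proof.
\end{proof}

\section{Asymptotic analysis}\label{sec:asymp}

We first justify moving the contour. We then choose its radius, bound $\sD$ near it, and evaluate the integral.

\subsection{Proof of Proposition \ref{prop:entire}}

By Lemma \ref{lem:gram}, it is enough to show that $\sC\sD$ is regular. For $w\in\cW_+$,
\[
R_z=\{w\}\cup R_z',\qquad R_z'=\{v_k:k\ne0\},\qquad v_k=\sqrt{-2\eta+4\pi\ii k}.
\]
Each $v_k$ with $k\neq0$ is analytic in $\Sigma$ and has positive real part there. So $w$ is the only root that crosses the imaginary axis. By Lemma \ref{lem:cut},
\begin{equation}\label{eq:Csplit}
\sC(z)=\frac{e^{-g(w)}}{w\,\omega(w)^\beta}\times(\text{a regular function}),\qquad \frac{W(w)^2}{w}=4w\,\omega(w)^2 .
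\end{equation}

We group the terms of $\sC\sD$ according to $S'=S\setminus\{w\}$ and $\hat S'=\hat S\setminus\{w\}$. Put
\[
\Pi(w)=\prod_{v\in S'}(v+w),\qquad\hat\Pi(w)=\prod_{v\in\hat S'}(v+w).
\]
By Lemma \ref{lem:cut}(b), the product of $W(v)^2$ over $S'$ is $\Pi(w)^2$ times a regular function, and similarly for $\hat S'$. Within a group, let $E$ denote the product of the regular factors common to its terms. These are a sign, the regular function in \eqref{eq:Csplit}, the factors of \eqref{eq:Cauchy} that do not involve $w$, and the weights of the roots in $S'$ and $\hat S'$ with $W$ replaced by $\widetilde W$.

\emph{Case $\beta=1$.} The term $S=S'$ equals $E\,Y(w)/w$, where $Y(w)=\Pi(w)^2e^{-g(w)}/\omega(w)$. By \eqref{eq:Cauchy}, adding $w$ to $S$ multiplies it by
\[
-\frac{\Pi(-w)^2}{2w\,\Pi(w)^2}\cdot4w\,\omega(w)^2e^{2g(w)}=-\frac{Y(-w)}{Y(w)} .
\]
Here we used that $g$ is odd and that $1/\omega(-w)=2\omega(w)$. The group therefore sums to $E\,(Y(w)-Y(-w))/w$, which is regular.

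\emph{Case $\beta=2$ and $|S'|=|\hat S'|$.} The term without $w$ equals $E\,Y(w)/w$, where now
\[
Y(w)=\Pi(w)^2\hat\Pi(w)^2e^{-g(w)}/\omega(w)^2 .
\]
Adding $w$ to both sets multiplies it by
\[
-\frac{\Pi(-w)^2\hat\Pi(-w)^2}{4w^2\,\Pi(w)^2\hat\Pi(w)^2}\cdot16w^2\omega(w)^4e^{2g(w)}=-\frac{Y(-w)}{Y(w)} .
\]
Again the sum $E\,(Y(w)-Y(-w))/w$ is regular.

\emph{Case $\beta=2$ and $|\hat S'|=|S'|+1$.} There is one term, with $S=S'\cup\{w\}$ and $\hat S=\hat S'$. It equals
\[
E\,\frac{\Pi(w)^2\hat\Pi(w)^2e^{-g(w)}}{w\,\omega(w)^2}\cdot\frac{\Pi(-w)^2}{\hat\Pi(w)^2}\cdot4w\,\omega(w)^2e^{g(w)+\gamma w^2/2}=4E\,\Pi(w)^2\Pi(-w)^2e^{\gamma w^2/2},
\]
which is regular. The case $|S'|=|\hat S'|+1$ is symmetric.

It remains to sum over the groups for $w$ in a compact subset of $\cW$. Let $n$ be the larger of the sizes of $S'$ and $\hat S'$. The Cauchy factor in $E$ is the $\beta$th power of an $n\times n$ determinant with entries $1/(v_j+v_k)$, completed by a row or column of ones if the sizes differ. The entries are bounded, so by Hadamard's inequality this factor is at most $C^nn^{\beta n/2}$. The remaining factors attached to a root $v_k$ are $O(e^{-|k|})$, because $\Re g(v_k)\le C-c|k|^{3/2}$. Thus, after multiplication by $w$, the groups with a given $n\ge1$ contribute at most $C^nn^{\beta n/2}/((n-1)!)^\beta$ in total. This is summable. So $w\,\sC\sD$ extends to an odd analytic function on $\cW$, and $\sC\sD$ is regular. \qed

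\subsection{Choice of the contour: proof of Proposition \ref{prop:saddle}}

For the rest of this section, $x=-\ell$ and $(\ell,\tau)$ is admissible. All constants are absolute, and $C_0$ is taken large in terms of them. Note that $\ell=O(\tau\kappa^2)$ and $\tau\kappa/5\le\sigma^2\le\tau\kappa$.

On $\cR$ we have $K=\kappa(1+O(\kappa^{-2}))$. Also $\log(1+e^\mu)-\mu$ and its first two derivatives are $O(e^{-\kappa^2/2})$. So \eqref{eq:A12} gives
\begin{align*}
f'(\mu)&=\frac K\pi\Big(\frac{\tau K^2}3+\frac{\beta K}{2\pi}-\ell\Big)-\frac{2-\beta}4+O\Big(\frac\tau\kappa\Big),\\
f''(\mu)&=\frac{\tau K}\pi-\frac\ell{\pi K}+\frac\beta{\pi^2}+O\Big(\frac\tau{\kappa^3}\Big)=\sigma^2\big(1+O(\kappa^{-2})\big).
\end{align*}
By \eqref{eq:kappa}, $f'(\kappa^2/2)=O(1+\tau/\kappa)$. Hence $f'$ has a unique real zero $\nu_*$ in $\cR$, and
\[
\nu_*-\frac{\kappa^2}2=O\Big(\frac1{\tau\kappa}+\frac1{\kappa^2}\Big),\qquad f(\nu_*)-f\Big(\frac{\kappa^2}2\Big)=O\Big(\frac1{\tau\kappa}+\frac\tau{\kappa^3}\Big).
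\]
Finally, \eqref{eq:A12} and Lemma \ref{lem:B} give
\begin{align*}
f\Big(\frac{\kappa^2}2\Big)={}&\tau\Big(\frac{\kappa^5}{15\pi}+\frac{\pi\kappa}6\Big)-\Big(\frac{\tau\kappa^2}3+\frac{\beta\kappa}{2\pi}\Big)\Big(\frac{\kappa^3}{3\pi}+\frac\pi{6\kappa}\Big)-\frac{(2-\beta)\kappa^2}8\\
&+\beta\Big(\frac{\kappa^4}{8\pi^2}-\frac16\log\kappa+\frac1{12}\log\pi+\frac16+\zeta'(-1)\Big)+O\Big(\frac\tau{\kappa^3}\Big).
\end{align*}
Collecting terms gives the stated value. \qed

\subsection{Bound of $\sD$}

\begin{lemma}\label{lem:D}
Let $\mu=\nu+\ii\theta\in\cR$. Then
\[
|\sD(-e^\mu)|\le\Big(\frac{\kappa}{\pi-|\theta|}\Big)^{C}.
\]
If in addition $|\theta|\le\pi-1$, then $|\sD(-e^\mu)-1|\le Ce^{-\tau\kappa/3}$.
\end{lemma}

\begin{proof}
Put $\rho=\sqrt{2\nu}=\kappa+O(\kappa^{-1})$. The roots $v=a+\ii b$ in $R_z$ are indexed by $\vartheta\in\theta+\pi+2\pi\Z$ through $v^2=-2\nu-2\ii\vartheta$. Thus
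\[
b^2=a^2+\rho^2,\qquad a|b|=|\vartheta| .
\]
With $m=\min\{1,|\vartheta|\}$, it follows that
\begin{equation}\label{eq:a}
\frac m{2\rho}\le a\le\frac{|\vartheta|}\rho,\qquad a|v|\ge|\vartheta| .
\end{equation}
By admissibility $\ell\le\tau\rho^2/2$, so
\begin{equation}\label{eq:g}
\Re g(v)=\tau a\Big(\frac{a^2}3-b^2\Big)+\ell a\le-\frac{\tau ab^2}2\le-\frac{\tau\rho|\vartheta|}2 .
\end{equation}

Next we bound $W(v)$. Let $U(q)=\log(1+e^{\mu-q^2/2})$. By \eqref{eq:W},
\[
\log|W(v)|=\frac1{2\pi}\int_\R\frac{a\Re U(q)+(b+q)\Im U(q)}{a^2+(b+q)^2}\,\dd q .
\]
We have $\Re U(q)\le\log2+\frac12(\rho^2-q^2)_+$. For $|q|\le\rho$, the bounds $|b|\ge\rho$ and \eqref{eq:a} give
\[
\tfrac a2(\rho^2-q^2)\le a\rho(\rho-|q|)\le|\vartheta||b+q| .
\]
Therefore
\[
\log|W(v)|\le\frac{\log2}2+\frac1{2\pi}\int_\R\frac{\psi(q)\,\dd q}{\sqrt{a^2+(b+q)^2}},\qquad\psi(q)=|\vartheta|1_{|q|\le\rho}+|\Im U(q)| .
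\]
Now $|\Im U|\le\pi$ everywhere, and $|\Im U(q)|\le2e^{(\rho^2-q^2)/2}$ for $|q|\ge2\rho$. So $\|\psi\|_\infty\le\pi+|\vartheta|$ and $\|\psi\|_1\le C\rho(1+|\vartheta|)$. Split the integral at $|b+q|=\rho$ and use $\rho/a\le2\rho^2/m$. This gives
\begin{equation}\label{eq:Wbound}
\log|W(v)|\le1+\|\psi\|_\infty\log\Big(1+\frac{2\rho}a\Big)+\frac{\|\psi\|_1}\rho\le C(1+|\vartheta|)\log\frac\kappa m .
\end{equation}

Insert \eqref{eq:a}, \eqref{eq:g} and \eqref{eq:Wbound} in the definition of $\epsilon_v$. If $|\vartheta|\ge1$, then by admissibility
\[
\epsilon_v\le\exp\big(|\vartheta|(C\log\kappa-\tau\rho/2)\big)\le e^{-\tau\kappa|\vartheta|/3},
\]
and these bounds sum to $O(e^{-\tau\kappa/3})$. A root with $|\vartheta|<1$ exists only if $|\theta|>\pi-1$. It is then unique, it has $|\vartheta|=\pi-|\theta|$, and it satisfies $\epsilon_v\le(\kappa/|\vartheta|)^C$. Both claims now follow from Lemma \ref{lem:gram}.
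\end{proof}

\subsection{Proof of Proposition \ref{prop:oneterm}}

By Proposition \ref{prop:entire}, the function $\Psi(\mu)=\Phi(-e^\mu)$ is entire and $2\pi\ii$-periodic, and we may take the radius in \eqref{eq:F} to be $e^{\nu_*}$. Thus
\begin{equation}\label{eq:twoarcs}
F_\beta(-\ell;\gamma,\tau)=\frac1{2\pi}\int_{-\pi+1}^{\pi-1}\Psi(\nu_*+\ii\theta)\,\dd\theta+\frac1{2\pi}\int_{\pi-1}^{\pi+1}\Psi(\nu_*+\ii\theta)\,\dd\theta .
\end{equation}

In the first integral, $\Psi=e^f(1+O(e^{-\tau\kappa/3}))$ by Lemma \ref{lem:D}. Cauchy's estimate applied to $f''-\sigma^2$ gives $f'''=O(\sigma^2\kappa^{-2})$ on the segment. So
\[
f(\nu_*+\ii\theta)=f(\nu_*)-\tfrac12f''(\nu_*)\theta^2+O(\sigma^2\kappa^{-2}|\theta|^3).
\]
The exponential of the error term differs from $1$ by at most $C\sigma^2\kappa^{-2}|\theta|^3e^{\sigma^2\theta^2/8}$. Hence the first term of \eqref{eq:twoarcs} equals
\[
\frac{e^{f(\nu_*)}}{\sqrt{2\pi f''(\nu_*)}}\Big(1+O\big(\sigma^{-1}\kappa^{-2}+e^{-\tau\kappa/10}\big)\Big).
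\]

In the second integral the bound of Lemma \ref{lem:D} blows up at $\theta=\pi$, and we use the subharmonicity of $\log|\Psi|$. Fix $\theta\in[\pi-1,\pi+1]$, and consider the circle of radius $\frac12$ about $\nu_*+\ii\theta$. Reduce its points modulo $2\pi\ii$. All but at most two of them then lie in $\cR$, and they satisfy $|\Re\mu-\nu_*|\le\frac12$ and $|\Im\mu|\ge\pi-\frac32$. At these points $\Re((\mu-\nu_*)^2)<-2.4$. Since $\cR$ is convex, Proposition \ref{prop:saddle} gives
\[
\Re f(\mu)-f(\nu_*)=\frac{\sigma^2}2\Big(\Re\big((\mu-\nu_*)^2\big)+O(\kappa^{-2})\Big)\le-\sigma^2 .
\]
By the sub-mean value inequality and Lemma \ref{lem:D},
\[
\log|\Psi(\nu_*+\ii\theta)|\le f(\nu_*)-\sigma^2+C\log\kappa+\frac C{2\pi}\int_0^{2\pi}\log\frac1{|\theta-\pi+\frac12\sin t|}\,\dd t .
\]
The last integral is bounded above uniformly in $\theta$. So the second term of \eqref{eq:twoarcs} is $O(e^{f(\nu_*)-\tau\kappa/10})$. Admissibility gives $\sigma e^{-\tau\kappa/10}=O(\sigma^{-1}\kappa^{-2})$, and the proposition follows. \qed

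\section{Proof of Proposition \ref{prop:gap}}\label{sec:gap}

We show that the tilted transition operator of the height profile has a spectral gap for every real $s$. Deducing a gap from a Doeblin bound and a Harnack bound is a standard argument for Feynman--Kac semigroups; see for instance \cite{CV16}. Our task is to verify these bounds. Constants in this section may depend on $s$.

\begin{lemma}\label{lem:moments}
Let $a>0$ and let $J\subset(0,\infty)$ be compact. If $X$ is any of the four variables in \eqref{eq:sandwich}, then $\E\,e^{a|X|}$ is bounded uniformly in $\tau\in J$, $\gamma$ and $\fh$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:sharp} bounds $\E\,e^{-a\cL(x,0;y,\tau)}$ uniformly in $x,y$ and in $\tau$ in compact sets. It remains to bound $\E\,e^{aM_{0,\tau}}$. Use \eqref{eq:three} with $t_1=1$, $t_2=1+\tau$ and $t_3=2+\max J$. Since $\E\,e^{aY}\ge1/\E\,e^{-aY}$ for any $Y$, the conditional exponential moments of the two outer terms are bounded below. Hence $\E\,e^{aM_{0,\tau}}\le C\,\E\,e^{a\cL(0,0;0,t_3)}$, which is finite by (F4).
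\end{proof}

Let $\cX=\{\ff\in C(\T):\max\ff=0\}$. Given $T>0$ and $\ff\in\cX$, write
\[
X_\ff=\max_\gamma\cH(\gamma,T;\ff),\qquad\ff^+=\cH(\cdot,T;\ff)-X_\ff\in\cX .
\]

\begin{lemma}\label{lem:Doeblin}
There is $T>0$ such that for all $\ff,\fg\in\cX$, the laws of $\ff^+$ and $\fg^+$ are at total variation distance at most $\frac12$.
\end{lemma}

\begin{proof}
By (F3), we can choose $T$ so that for large $L$, the laws at time $2TL^{3/2}$ of TASEP started from any two configurations are within $\frac12$ of each other. Take initial configurations whose rescaled height functions converge uniformly to $\ff$ and $\fg$. Spatial increments of the height are functions of the configuration, and total variation distance is lower semicontinuous under weak convergence. By (F2), the bound therefore holds for any finite family of increments of $\ff^+$ and $\fg^+$. Such families generate the Borel $\sigma$-algebra of $\cX$.
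\end{proof}

Fix this $T$. On the bounded Borel functions on $\cX$, with the supremum norm, define
\[
Q_s\varphi(\ff)=\E\big[e^{sX_\ff}\varphi(\ff^+)\big].
\]
By Lemma \ref{lem:moments}, the map $s\mapsto Q_s$ is entire in operator norm.

\begin{lemma}\label{lem:PF}
For each real $s$ there are $\lambda>0$, $\delta\in(0,1)$, a function $u$ with $C^{-1}\le u\le C$, and a positive linear functional $\mathsf m$ with $\mathsf m(1)=1$, such that
\[
\|\lambda^{-n}Q_s^n\varphi-\mathsf m(\varphi)u\|\le C\delta^n\|\varphi\|\qquad\text{for all $n$ and $\varphi$.}
\]
\end{lemma}

\begin{proof}
Let $u_n=Q_s^n1$. By (F1), $u_n(\ff)=\E\exp(s\max_\gamma\cH(\gamma,nT;\ff))$. For $n\ge2$, let $(x_*,y_*)$ be a maximizer for $M_{T,nT}$. Then
\[
\cL(x_\ff,0;x_*,T)\le\max_\gamma\cH(\gamma,nT;\ff)-M_{T,nT}\le M_{0,T}.
\]
Condition on $\cL(\cdot,T;\cdot,nT)$ and apply Lemma \ref{lem:moments}. We see that $u_n(\ff)/\E\,e^{sM_{T,nT}}$ is bounded above and below by positive constants. The same lemma bounds $u_1$ above and below. Therefore
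\begin{equation}\label{eq:Harnack}
\sup u_n\le C\inf u_n\qquad\text{for all }n\ge0 .
\end{equation}

It is enough to treat real $\varphi$. The functions $\varphi_n=Q_s^n\varphi/u_n$ satisfy $\varphi_{n+1}(\ff)=\int\varphi_n\,\dd P_{n,\ff}$, where
\[
P_{n,\ff}(A)=\frac{\E\big[e^{sX_\ff}u_n(\ff^+)1_A(\ff^+)\big]}{u_{n+1}(\ff)}
\]
is a probability measure. Choose $b$ with $\prob(|X_\ff|>b)\le\frac18$ for all $\ff$. By \eqref{eq:Harnack}, there is $c\in(0,1)$ such that
\[
P_{n,\ff}(A)\ge c\,\prob(\ff^+\in A,\ |X_\ff|\le b).
\]
By Lemma \ref{lem:Doeblin}, $P_{n,\ff}$ and $P_{n,\fg}$ have a common part of mass at least $c(\frac12-\frac18-\frac18)=c/4$. So the intervals $[\inf\varphi_n,\sup\varphi_n]$ are nested, and their lengths shrink at least by the factor $\delta=1-c/4$ at each step. Call their common point $\mathsf m(\varphi)$. Then
\begin{equation}\label{eq:contract}
|Q_s^n\varphi-\mathsf m(\varphi)u_n|\le2\delta^n\|\varphi\|\,u_n .
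\end{equation}

The functional $\mathsf m$ is linear and positive, and $\mathsf m(1)=1$. Put $\lambda=\mathsf m(u_1)=\lim u_{n+1}/u_n>0$. Then $\mathsf m(Q_s\varphi)=\lim\varphi_{n+1}u_{n+1}/u_n=\lambda\,\mathsf m(\varphi)$. Thus $\mathsf m(u_n)=\lambda^n$, and \eqref{eq:Harnack} gives $C^{-1}\le\lambda^{-n}u_n\le C$. Taking $\varphi=u_1$ in \eqref{eq:contract} shows that $\lambda^{-n}u_n$ converges uniformly, with error $O(\delta^n)$, to a limit $u$. The lemma now follows from \eqref{eq:contract}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
By Lemma \ref{lem:PF}, for real $s_0$ the number $\lambda=\lambda(s_0)$ is a simple eigenvalue of $Q_{s_0}$, and the rest of the spectrum lies in the disk of radius $\delta\lambda$. By analytic perturbation theory \cite[Chapter VII]{Kato}, for $s$ in a complex neighborhood of $s_0$,
\[
Q_s^n=\lambda(s)^n\big(\mathsf P_s+O(e^{-cn})\big),
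\]
where the eigenvalue $\lambda(s)$ and the rank-one projection $\mathsf P_s$ are analytic. For real $s$ they agree with those of Lemma \ref{lem:PF}. So $\tilde\Lambda=T^{-1}\log\lambda$ is real-analytic on $\R$.

Let $X=\max_\gamma\cH(\gamma,1;\fh)$, and define
\[
\varpi_s(\varphi)=\E\big[e^{sX}\varphi(\cH(\cdot,1;\fh)-X)\big],\qquad\varphi_{s,r,\gamma}(\ff)=\E\,e^{s\cH(\gamma,r;\ff)} .
\]
By Lemma \ref{lem:moments}, both are entire in $s$ and locally bounded, uniformly in $r\in[1,T+1)$ and $\gamma$. For real $s$, the quantities $\varpi_s(1)$ and $\inf\varphi_{s,r,\gamma}$ are also bounded below by a positive constant. By (F1),
\[
\E\,e^{s\cH(\gamma,\tau;\fh)}=\varpi_s\big(Q_s^n\varphi_{s,r,\gamma}\big).
\]
The proposition follows with $\tilde\Theta(s;r,\gamma,\fh)=e^{-(1+r)\tilde\Lambda(s)}\,\varpi_s(\mathsf P_s\varphi_{s,r,\gamma})$.
\end{proof}

\end{document}
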